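\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\gain}{gain}
\newcommand{\F}{\mathbb{F}}
\newcommand{\WJ}{\mbox{\sc Weighted-Jump}}
\newcommand{\CJ}{\mbox{\sc Code-Jump}}

\title[Two Deterministic Bounds]{Two Deterministic Bounds for Policy Iteration and Acyclic Unique Sink Orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic policy iteration rule that finds the sink of any
acyclic unique sink orientation of a $d$-dimensional grid of side length $k$
in $(C\log k)^d\,k^{C\sqrt d}$ steps, for an absolute constant $C$. Earlier
deterministic bounds all have the form $k^{cd}$ with $c\ge 1/2$. As a
consequence, discounted Markov decision processes and turn-based stochastic
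games with $d$ states and polynomially many actions can be solved
deterministically with $2^{O(d\log\log d)}$ arithmetic operations. For the
$d$-cube, a second algorithm needs $O(1.6^d)$ vertex queries, improving on
the bound $O(1.606^d)$ that Szab\'o and Welzl obtained in 2001.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Policy iteration} \cite{How} is a standard method for solving Markov
decision processes (MDPs) and turn-based stochastic games. A policy selects
one of at most $k$ actions in each of $d$ states. The method evaluates the
current policy, determines the improving actions, and switches to improving
actions in one or more states. A \emph{switching rule} decides which switches
are made. No policy occurs twice, so every rule stops within $k^d$ steps.

The policies are the vertices of a product of simplices, or \emph{grid}, and
the improving switches define an \emph{acyclic unique sink orientation}
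(AUSO) of this grid \cite{SW,GMR}. In the abstract version of the problem, a
\emph{query} reveals the directions of the edges at one vertex, and the task
is to find the sink with few queries.

With randomization, one can do far better than $k^d$. Kalyanakrishnan, Misra
and Gopalan \cite{KMG} gave a simple rule with at most $(2+\ln(k-1))^d$
expected steps on MDPs. Variants of \textsc{Random-Facet} need only
$\exp(O(\sqrt{d\log k}))$ expected queries on any grid AUSO; see
\cite{Zw,HZ} for the latest analyses.

Deterministic methods have so far saved only a constant factor in the
exponent. For cubes ($k=2$), the refined Fibonacci Seesaw of Szab\'o and
Welzl \cite{SW} makes $O(1.606^d)$ queries. It does not use acyclicity, and
we know of no better bound that does. For MDPs, Gupta and Kalyanakrishnan
\cite{GuK} obtained $k^{0.6834d}$ by extending the Seesaw, and $k^{0.7207d}$
for a switching rule, up to polynomial factors. Barba et al.\
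\cite{Ba1,Ba2} took up the derandomization problem for grids and solved
dimension two with $O(k)$ queries, which gives $O(k)^{\lceil d/2\rceil}$ in
general. To our knowledge, it has been open whether $k^{o(d)}$ queries
suffice for any deterministic algorithm, let alone for a switching rule.

We answer this question affirmatively. Our rule \WJ\ takes at most
$$
(C\log k)^d\cdot k^{C\sqrt d}
$$
steps, each computable in polynomial time. This is $k^{o(d)}$ whenever $d$
and $k$ both tend to infinity. For $k\le 2^{\sqrt d}$ it is $O(\log k)^d$,
which matches the randomized bound of \cite{KMG} up to a constant factor in
the base. For fixed $d$, the exponent of $k$ drops from $\lceil d/2\rceil$ to
$O(\sqrt d)$. Some power of $k$ is unavoidable, since deterministic
algorithms need $\Omega(k)$ queries \cite{Ba1}.

The result is also new for MDPs and stochastic games, if the number of
arithmetic operations is to be bounded in terms of $d$ and $k$ alone. For
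MDPs, deterministic linear programming \cite{Ch} needs $d^{(1/2+o(1))d}k$
operations. Thus for $k=d$, say, all the deterministic bounds above are
$2^{\Theta(d\log d)}$, while ours is $2^{O(d\log\log d)}$. Kozachinskiy
\cite{Ko} passed the $2^{\Theta(d\log d)}$ mark for discounted games without
chance moves, and noted that his method does not cover stochastic games.
Recent preprints give a strongly polynomial algorithm in the absence of
chance moves (see \cite[Theorem~2]{LXF}), and an algorithm for stochastic
mean-payoff games that is quasipolynomial in the bit length of the input
\cite{OAI}. These work with the numerical data of a game and do not apply to
abstract orientations.

Our first bound says nothing for small $k$, so we treat cubes separately. We
show that $O(1.6^d)$ queries suffice there. The numerical gain over \cite{SW}
is modest, and its interest lies in the use of acyclicity.

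Both proofs start from the idea behind G\"artner and Kaibel's analysis of
\textsc{Random-Edge} \cite{GK}: the $h$-vector shows that few vertices have
small out-degree, while a vertex of large out-degree reaches many others and
can leave many of them behind. (Mansour and Singh \cite{MS} used a similar
dichotomy for policy iteration.) In \cite{GK}, a random step profits from the
large reach. We use instead that a large reach must meet a sparse family of
targets fixed in advance. The walk jumps into a target, and we count the
vertices of small out-degree \emph{inside the targets}. For grids, the targets
are subgrids defined by multiplicative weights, in the spirit of Clarkson's
algorithm \cite{Cl}. For cubes, they are faces and linear codes.

\section{A Bound for General Grids}
\label{sec:grids}

Let $d\ge1$, $k\ge2$ and $K=\{0,\dots,k-1\}$. We call the elements of $K$
\emph{labels}. Logarithms are binary, and $L:=\lceil\log k\rceil$. A
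\emph{grid} has the vertex set $V=K_1\times\dots\times K_d$ with nonempty
sets $K_s\subseteq K$. Two vertices are adjacent if they differ in exactly
one coordinate. A \emph{subgrid} is a product of nonempty subsets of the
$K_s$. An AUSO is an acyclic orientation in which every subgrid has exactly
one sink. By acyclicity, this sink is reachable from all vertices of the
subgrid.

Fix an AUSO. Let $\out_s(v)$ be the set of labels $a\in K_s$ such that
replacing $v_s$ by $a$ gives an out-neighbor of $v$. The \emph{box} of $v$ is
the subgrid
$$
B(v)\ :=\ \prod_{s=1}^d\big(\{v_s\}\cup\out_s(v)\big)\ .
$$
A switching rule moves from $v$ to a vertex of $B(v)\setminus\{v\}$.

We need the following refinement of the $h$-vector, due to G\"artner, Morris
and R\"ust \cite{GMR}; see also \cite{TK} for its use in randomized policy
iteration. We include the short proof.

\begin{lemma}\label{lem:index}
For every subgrid $U=R_1\times\dots\times R_d$, the map
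$v\mapsto\big(|\out_s(v)\cap R_s|\big)_{s=1}^d$ is a bijection from $U$ to
$\prod_s\{0,\dots,|R_s|-1\}$.
\end{lemma}

\begin{proof}
Write $o_s(v)=|\out_s(v)\cap R_s|$. A vertex $v$ is the sink of a subgrid
$\prod_sT_s\subseteq U$ if and only if each $T_s$ contains $v_s$ and avoids
$\out_s(v)$. Summing $\prod_s x_s^{|T_s|}$ over all subgrids of $U$, grouped
by their sinks, gives
$$
\sum_{v\in U}\prod_s x_s(1+x_s)^{|R_s|-1-o_s(v)}
\ =\ \prod_s\big((1+x_s)^{|R_s|}-1\big)\ .
$$
Divide by $\prod_sx_s$ and put $y_s=1+x_s$. The right-hand side becomes
$\prod_s(1+y_s+\dots+y_s^{|R_s|-1})$, and comparing coefficients proves the
claim.
\end{proof}

In particular, every subgrid has a unique source. The source of $B(v)$ is
$v$, so walking backwards within $B(v)$ always ends at $v$. Hence \emph{every
vertex of $B(v)$ is reachable from $v$}, and a switching rule never visits a
vertex twice.

Our targets are built from a standard polynomial hash family (cf.\
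\cite{CW}). Its members are counted with multiplicity.

\begin{lemma}\label{lem:hash}
For every power of two $r\ge2$, one can construct in time polynomial in $r$
and $k$ a family $\mathcal G_r$ of at most $8(rL)^3$ subsets of $K$ such that
\begin{enumerate}
\item every label lies in exactly a fraction $1/r$ of the members, and
\item every set of at least $r$ labels meets at least one third of the
members.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be the power of two with $rL\le q<2rL$, and fix $Z\subseteq\F_q$ of
size $q/r$. For $a\in K$, let $f_a$ be the polynomial of degree less than $L$
whose coefficients are the binary digits of $a$. The family consists of the
sets
$$
G\ =\ \{a\in K: y f_a(x)+z\in Z\}\ ,\qquad (x,y,z)\in\F_q^3\ .
$$
Choose $(x,y,z)$ uniformly at random. Part~(1) holds because $z$ is uniform.
For $a\ne b$, we have $f_a(x)=f_b(x)$ with probability at most $L/q\le1/r$.
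Given such an $x$, both labels lie in $G$ with probability $1/r$. Given any
other $x$, they do so with probability $1/r^2$. Thus
$\mathbb P[a,b\in G]\le2/r^2$. If $|A|=r$ and $X=|A\cap G|$, then
$\mathbb E[X]=1$ and $\mathbb E[X^2]\le3$. The Cauchy--Schwarz inequality
gives $\mathbb P[X>0]\ge1/3$.
\end{proof}

Besides the current vertex $v$, our rule maintains a \emph{level function}
$\ell:K\to\{0,1,2,\dots\}$, which is shared by all coordinates. The
\emph{weight} of a set $G\subseteq K$ is
$w_\ell(G):=\sum_{a\in G}2^{\ell(a)}$. Let
$$
A_s(v,\ell)\ :=\ \{a\in\out_s(v):\ell(a)\ge\ell(v_s)\}
$$
be the set of improving labels to which coordinate $s$ can switch without
losing level. We set $\lambda:=\lceil\log(2dL)\rceil$. For every integer $i$
with $\sqrt d\le i\le d$, we put $\beta_i:=\lceil\lambda\sqrt d/i\rceil$, and
we let $r_i$ be the power of two with
\begin{equation}\label{eq:r}
16\cdot2^{\beta_i}\,\frac di\ \le\ r_i\ <\ 32\cdot2^{\beta_i}\,\frac di\ .
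\end{equation}
Then $1\le\beta_i\le\lambda$ and $r_i\le2^{2\lambda+5}$. Consequently, the
number of pairs $(i,G)$ with $G\in\mathcal G_{r_i}$ is $2^{O(\lambda)}$. All
constants hidden in this section are absolute.

\begin{definition}[rich and poor pairs]
Let $\sqrt d\le i\le d$. The pair $(v,\ell)$ is \emph{$i$-rich} if
$|A_s(v,\ell)|\ge r_i$ holds for at least $i$ coordinates $s$. It is
\emph{poor} if it is not $i$-rich for any such $i$.
\end{definition}

The rule \WJ\ starts at an arbitrary vertex with $\ell=0$. As long as $v$ is
not the sink, it performs one of the following two steps.
\begin{itemize}
\item[(J)] If $(v,\ell)$ is $i$-rich for some $i$, take the smallest such
$i$. For $G\in\mathcal G_{r_i}$, let $I(G)$ be the set of coordinates $s$ for
which $A_s(v,\ell)$ meets $G$. Choose the first $G\in\mathcal G_{r_i}$ that
maximizes
$$
\gain(G)\ :=\ \beta_i\,|I(G)|\ -\ \frac32\,d\,2^{\beta_i}\,
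\frac{w_\ell(G)}{w_\ell(K)}\ .
$$
For each $s\in I(G)$, replace $v_s$ by the smallest label in
$A_s(v,\ell)\cap G$. Then raise the level of every label in $G$ by $\beta_i$.
\item[(R)] If $(v,\ell)$ is poor, follow the first outgoing edge of $v$ and
reset $\ell$ to $0$.
\end{itemize}

In step (J), Lemma~\ref{lem:hash} and~(\ref{eq:r}) show that the average gain
over $\mathcal G_{r_i}$ is at least $i\beta_i/3-3i/32$. The chosen set
therefore satisfies
\begin{equation}\label{eq:gain}
\gain(G)\ \ge\ \frac{i\beta_i}{5}\ \ge\ \frac{\lambda\sqrt d}{5}\ .
\end{equation}
In particular $I(G)\neq\emptyset$, so \WJ\ is a switching rule.

Cut the sequence of pairs $(v,\ell)$ of a run at every step (R), and call the
pieces \emph{rounds}. Every round starts with $\ell=0$ and ends with a poor
pair. (This includes the last round, since all sets $A_s$ are empty at the
sink.) We first show that rounds are short, and then that few vertices can
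end a round.

Consider the potential
$$
\Phi(v,\ell)\ :=\ \sum_{s=1}^d\big(\log w_\ell(K)-\ell(v_s)\big)\ .
$$
It is nonnegative, and it equals $d\log k\le dL$ at the start of a round. A
step (J) increases $\sum_s\ell(v_s)$ by at least $\beta_i|I(G)|$. It
multiplies $w_\ell(K)$ by at most $1+2^{\beta_i}w_\ell(G)/w_\ell(K)$. Since
$\log(1+x)\le\frac32x$ for $x\ge0$, the potential drops by at least
$\gain(G)$. By~(\ref{eq:gain}), a round contains at most
\begin{equation}\label{eq:M}
M\ :=\ \big\lfloor 5\sqrt d\,L/\lambda\big\rfloor
\end{equation}
steps (J), and $\Phi\le dL$ holds at all times. Levels never exceed
$\lambda M$, so every step takes time polynomial in $d$ and $k$.

Now let $(v,\ell)$ be the last pair of a round. We claim that $v$ is
determined by the following data:
\begin{itemize}
\item[(i)] the function $\ell$;
\item[(ii)] the numbers $g_s:=\max_{a\in K}\ell(a)-\ell(v_s)$ for
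$1\le s\le d$;
\item[(iii)] the numbers $n_s:=|A_s(v,\ell)|+1$ for $1\le s\le d$.
\end{itemize}
Items (i) and (ii) determine the sets
$R_s=\{a\in K_s:\ell(a)\ge\ell(v_s)\}$. The subgrid $\prod_sR_s$ contains
$v$, and $\out_s(v)\cap R_s=A_s(v,\ell)$. By Lemma~\ref{lem:index}, item
(iii) then identifies $v$. It remains to count the possibilities for the
three items.

The function $\ell$ is determined by the at most $M$ pairs $(i,G)$ chosen
during the round. It does not depend on which coordinates were switched. The
number of possibilities for (i) is therefore at most
\begin{equation}\label{eq:one}
2^{O(\lambda M)}\ =\ 2^{O(\sqrt d\,L)}\ .
\end{equation}

Since $\max_a\ell(a)\le\log w_\ell(K)$, the nonnegative integers $g_s$ sum to
at most $\Phi(v,\ell)\le dL$. The number of possibilities for (ii) is thus at
most
\begin{equation}\label{eq:two}
\binom{dL+d}{d}\ \le\ \big(e(L+1)\big)^d\ .
\end{equation}

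For (iii) we use that $(v,\ell)$ is poor. For every $i\ge\sqrt d$, the $i$-th
largest of the numbers $n_s$ is at most $r_i$. Fewer than $\sqrt d$ numbers
remain, and each is at most $k$. Hence
$\prod_sn_s\le P:=k^{\sqrt d}\prod_{i\ge\sqrt d}r_i$. By~(\ref{eq:r}) and
$d^d/d!\le e^d$,
\begin{align*}
\log P\ &\le\ \sqrt d\,L+\sum_{i=1}^d
\Big(6+\frac{\lambda\sqrt d}{i}+\log\frac di\Big)\\
&\le\ \sqrt d\,L+8d+\sqrt d\,\lambda(1+\ln d)\ =\ O(d+\sqrt d\,L)\ .
\end{align*}
The last estimate holds because $\lambda\le2+\log d+\log L$, so that
$\lambda(1+\ln d)=O(1+\log^2d+\log^2L)=O(\sqrt d+L)$. The number of vectors
of $d$ positive integers with product at most $P$ is at most
\begin{equation}\label{eq:three}
\sum_{n_1,\dots,n_d\ge1}\Big(\frac{P}{n_1\cdots n_d}\Big)^2
\ =\ P^2\Big(\frac{\pi^2}{6}\Big)^d\ =\ 2^{O(d+\sqrt d\,L)}\ .
\end{equation}

Different rounds end at different vertices. The number of rounds is therefore
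bounded by the product of (\ref{eq:one}), (\ref{eq:two})
and~(\ref{eq:three}). Each round visits at most $M+1$ vertices, and
$L\le2\log k$. This establishes our main result.

\begin{theorem}\label{thm:grid}
There is an absolute constant $C$ such that, on every AUSO of a
$d$-dimensional grid with at most $k$ labels per coordinate and from every
start vertex, the deterministic rule \WJ\ reaches the sink after visiting at
most
$$
(C\log k)^d\cdot k^{C\sqrt d}
$$
vertices. Each step takes one query and time polynomial in $d$ and $k$.
\end{theorem}

\begin{corollary}
Every discounted turn-based stochastic game (in particular, every discounted
MDP) with $d$ states and at most $k$ actions per state can be solved
deterministically with $(C'\log k)^d\,k^{C'\sqrt d}$ arithmetic operations
and comparisons. The constant $C'$ does not depend on the rewards, the
transition probabilities or the discount factor.
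\end{corollary}

\begin{proof}
We recall the standard reduction, including the treatment of ties. For
$x\in\mathbb R^d$, let $Q_{s,a}(x)$ be the reward of action $a$ in state $s$
plus the discounted expectation of $x$ at the next state. For a policy $v$ of
the maximizer, let $(T_vx)_s$ be $Q_{s,v_s}(x)$ at the maximizer's states and
$\min_aQ_{s,a}(x)$ at the others. The map $T_v$ is a monotone contraction.
Let $x^v$ be its fixed point.

Put $a\in\out_s(v)$ if $(Q_{s,a}(x^v),a)$ is lexicographically larger than
$(x^v_s,v_s)$. Let $v'$ arise from $v$ by switching to $a$ in state $s$. If
$Q_{s,a}(x^v)=x^v_s$, then $x^{v'}=x^v$. Otherwise, monotonicity shows that
$\sum_jx_j^{v'}-\sum_jx_j^v$ has the sign of $Q_{s,a}(x^v)-x_s^v$. Thus every
edge points to the endpoint with the lexicographically larger pair
$(\sum_jx^v_j,\sum_jv_j)$, and we have an acyclic orientation.

If $v$ is a sink of a subgrid, then $x^v$ solves the optimality equations of
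the corresponding subgame. These have a unique solution, the value vector
\cite{Sh}. Moreover, $v_s$ is the largest action of the subgame that attains
the maximum in state $s$. So the sink is unique, and the global sink is an
optimal policy.

If the minimizer has no states, a query amounts to solving a linear system.
In general, it amounts to solving the minimizer's MDP, which we do in the
same way after changing signs. Multiplying the two bounds from
Theorem~\ref{thm:grid} proves the claim, since the two dimensions add up to
$d$.
\end{proof}

\section{A Bound for Cubes}
\label{sec:cubes}

In a cube, each coordinate offers at most one improving label, so the targets
of Section~\ref{sec:grids} are of no use. We proceed in two stages. The first
solves a family of faces recursively, in order to get past all vertices of
large out-degree. The second jumps into linear codes. Its analysis counts
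vertices in the $t$-reach of a vertex, as in \cite{GK}, but with $t$
proportional to $d$. The resulting algorithm follows several walks and is not
a switching rule.

\subsection{The Two Stages}

Fix an AUSO of the cube $\F_2^d$. Its subgrids are its faces. Let $S(v)$ be
the set of coordinates in which $v$ has an outgoing edge, so that $B(v)$ is a
face of dimension $|S(v)|$. Let $h$ denote the binary entropy function. We
fix constants $\delta,\theta,\tau$ with
$$
0<\delta<\tfrac12\ ,\qquad 0<\tau<\theta\le\tfrac14\ ,\qquad h(\tau)<\theta\ ,
$$
and put $m:=\lfloor\theta d\rfloor$, $t:=\lfloor\tau d\rfloor$ and
$b:=\lfloor\sqrt d\rfloor$. We assume that $d$ is sufficiently large.

\begin{definition}[low vertex]
A vertex $u$ is \emph{low} if $|S(v)|\le\delta d$ holds for all vertices $v$
reachable from $u$, including $u$ itself.
\end{definition}

\begin{lemma}\label{lem:faces}
There is a family of at most $\big(\frac2{1+\delta}+o(1)\big)^b$ faces of
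codimension $b$ such that, in every AUSO, the sink of at least one of them is
low.
\end{lemma}

\begin{proof}
Generate a random face by choosing $b$ distinct coordinates one after another
and fixing them to random values. Let $F$ be a face of dimension greater than
$\delta d$. Given the earlier choices, each chosen coordinate is free in $F$
with probability at least $\delta-b/d$. If it is not free, its value agrees
with $F$ with probability $1/2$. So the random face meets $F$ with
probability at least $p:=\big((1+\delta-b/d)/2\big)^b$. There are $3^d$
faces, and $3^de^{-2d}<1$. Hence some family of at most $\lceil2d/p\rceil$
faces of codimension $b$ meets every such $F$. This number has the claimed
form.

Fix a topological order of the AUSO. Among the sinks of the faces in the
family, let $u$ be the last one. No vertex after $u$ lies in a face of the
family. If $v\ne u$ is reachable from $u$, then all of $B(v)$ comes after
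$u$. Thus $B(v)$ meets no face of the family, and $|S(v)|\le\delta d$.
Finally, $|S(u)|\le b\le\delta d$.
\end{proof}

For the second stage we need a substitute for the $h$-vector inside a linear
subspace. It comes from the usual triangular form of the polynomial method. A
related linear independence argument appears in \cite{HGDJ}.

\begin{lemma}\label{lem:poly}
A linear subspace $Z\subseteq\F_2^d$ of dimension $D$ contains at most
$\sum_{i\le j}\binom Di$ vertices $v$ with $|S(v)|\le j$.
\end{lemma}

\begin{proof}
For each such $v$, let $p_v(x)=\prod_{s\in S(v)}(1+x_s+v_s)$. This is the
indicator function of a face whose sink is $v$. Thus $p_v(v)=1$, and
$p_v(u)=0$ for every $u$ after $v$ in a topological order. The restrictions
of the $p_v$ to $Z$ are therefore linearly independent over $\F_2$. In
coordinates on $Z$, they are multilinear polynomials of degree at most $j$ in
$D$ variables.
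\end{proof}

The next lemma supplies the codes. Its second part is the list-decoding
argument of Zyablov and Pinsker \cite{ZP}.

\begin{lemma}\label{lem:codes}
There are a constant $c$ and matrices $H_1,\dots,H_d\in\F_2^{m\times d}$ of
rank $m$ with the following properties.
\begin{enumerate}
\item Let $S$ be a set of at least three coordinates, and let
$j=\min\{|S|-2,m\}$. For some $\nu$, the first $j$ rows of $H_\nu$,
restricted to the columns in $S$, are linearly independent.
\item For all $\nu$ and all $y\in\F_2^m$, fewer than $2^c$ vectors $z$ of
Hamming weight $t$ satisfy $H_\nu z=y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the matrices independently and uniformly at random. The probability
that one of them has rank less than $m$ is at most $d2^{m-d}$. For fixed $S$
and $\nu$, the rows in~(1) are dependent with probability at most
$2^{j-|S|}\le1/4$. So (1) fails with probability at most $2^d4^{-d}$.

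Let $\varepsilon=\theta-h(\tau)$ and $c=\lceil2/\varepsilon\rceil$. Any $2^c$
distinct vectors include $c$ linearly independent ones, whose images under a
random matrix are independent and uniform. So (2) fails with probability at
most
$$
d\,2^m\bigg(\binom dt2^{-m}\bigg)^c\ \le\ d\,2^d\,2^{c(1-\varepsilon d)}
\ \le\ d\,2^{c-d}\ .
$$
The three failure probabilities sum to less than one.
\end{proof}

For $0\le j\le m$, let $Z_{\nu,j}$ be the kernel of the first $j$ rows of
$H_\nu$. It has dimension $d-j$. Put $Z_j:=\bigcup_\nu Z_{\nu,j}$ and
$$
j(v)\ :=\ \max\big\{0,\min\{|S(v)|-2,\,m\}\big\}\ .
$$
The rule \CJ\ moves from a non-sink $v$ to the first vertex $v'\ne v$ in
$B(v)\cap Z_{j(v)}$. Such a vertex exists. This is clear if $j(v)=0$.
Otherwise, by Lemma~\ref{lem:codes}(1), some $Z_{\nu,j(v)}$ meets $B(v)$ in
$2^{|S(v)|-j(v)}\ge4$ vertices.

\begin{lemma}\label{lem:walk}
Started at a low vertex, \CJ\ visits at most $2^{\rho d+o(d)}$ vertices,
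where $\rho=\max\{\rho_1,\rho_2\}$ and
$$
\rho_1\ :=\ (1-\theta)\,h\Big(\frac\theta{1-\theta}\Big)\ ,\qquad
\rho_2\ :=\ h(\delta)-\theta\,h\Big(\frac\tau\theta\Big)\ .
$$
\end{lemma}

\begin{proof}
Among any $m+1$ consecutive steps there is a step from $v$ to $v'$ with
$j(v')\le j(v)$. It suffices to count the endpoints $v'$ of these steps. With
$j=j(v)$, we have $v'\in Z_j$, and one of the following holds:
\begin{itemize}
\item[(a)] $|S(v')|\le j+2$;
\item[(b)] $j=m$ and $|S(v')|>m+2$.
\end{itemize}

Let $x=\theta/(1-2\theta)$. Then $x\le1/2$ and $x(1+x)<1$. For fixed $\nu$
and $j\le m$, Lemma~\ref{lem:poly} bounds the number of vertices of type~(a)
in $Z_{\nu,j}$ by
$$
\sum_{i\le j+2}\binom{d-j}{i}\ \le\ \frac{(1+x)^{d-j}}{x^{j+2}}
\ \le\ \frac{(1+x)^{(1-\theta)d}}{x^{\theta d+2}}\ =\ x^{-2}\,2^{\rho_1d}\ .
$$
There are $d(m+1)$ choices of $\nu$ and $j$.

For a vertex $v'$ of type~(b), the box $B(v')$ contains at least $\binom mt$
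vertices $v'+z$ with $z$ of weight $t$. They are all reachable from the low
start vertex, so their out-degrees are at most $\delta d$. By
Lemma~\ref{lem:index}, the whole cube has only
$\sum_{i\le\delta d}\binom di\le2^{h(\delta)d}$ vertices of such out-degree.
If $u=v'+z$ with $v'\in Z_{\nu,m}$, then $H_\nu z=H_\nu u$. By
Lemma~\ref{lem:codes}(2), a given $u$ therefore arises from at most $d2^c$
vertices $v'$. The number of vertices of type~(b) is thus at most
$$
d\,2^c\,2^{h(\delta)d}\Big/\binom mt\ =\ 2^{\rho_2d+o(d)}\ .\qedhere
$$
\end{proof}

Let $T(d)$ be the least number of queries with which a deterministic decision
tree finds and queries the sink of every AUSO of the $d$-cube. The two stages
combine as follows.

\begin{lemma}\label{lem:rec}
If $\alpha>\max\{2/(1+\delta),\,2^\rho\}$, then $T(d)=O(\alpha^d)$.
\end{lemma}

\begin{proof}
Choose $\alpha_0$ strictly between this maximum and $\alpha$. Find the sinks
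of all faces from Lemma~\ref{lem:faces} recursively. We cannot tell which of
them is low, so we run \CJ\ from all of them in parallel, until one walk
reaches the global sink. By Lemmas~\ref{lem:faces} and~\ref{lem:walk},
$$
T(d)\ \le\ \alpha_0^{\,b}\,\big(T(d-b)+\alpha_0^{\,d}\big)
$$
for large $d$. For large $d$ we also have $(\alpha_0/\alpha)^b\le1/2$ and
$\alpha_0^{\,b+d}\le\alpha^d/2$. The claim follows by induction.
\end{proof}

\subsection{Choice of the Parameters}

We take $\delta=0.252$, $\theta=0.225$ and $\tau=0.036$. This is admissible,
because $h(\tau)<0.2237<\theta$. Moreover,
$$
\rho_1<0.6736\ ,\qquad \rho_2<0.8145-0.1427=0.6718\ ,\qquad
\frac2{1+\delta}<1.5975\ .
$$
Since $2^{0.6736}<1.596$, Lemma~\ref{lem:rec} gives $T(d)=O(1.599^d)$. The
faces and the matrices were only shown to exist, but the product construction
of Szab\'o and Welzl \cite{SW} turns this bound into a uniform algorithm.

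\begin{theorem}
There is a deterministic algorithm that finds the sink of any AUSO of the
$d$-cube with $O(1.6^d)$ queries and in time $1.6^d\cdot d^{O(1)}$.
\end{theorem}

\begin{proof}
Fix a constant $d_0\ge1$ with $T(d_0)\le1.6^{d_0}$, and an optimal decision
tree for dimension $d_0$. If $d<d_0$, we query all vertices. Otherwise, for
$y\in\F_2^{d_0}$, let $u(y)$ be the sink of the face in which the first $d_0$
coordinates equal $y$. Declare a coordinate $s\le d_0$ outgoing at $y$ if
$s\in S(u(y))$.

A point $y$ of a face $F$ of the $d_0$-cube has no outgoing coordinate within
$F$ if and only if $u(y)$ is the sink of $F\times\F_2^{d-d_0}$. So every face
$F$, and in particular every edge, has exactly one such point, and we obtain
a unique sink orientation of the $d_0$-cube. It is acyclic, because an edge
from $y$ to $y'$ gives a directed path from $u(y)$ to $u(y')$.

We run the fixed decision tree on this orientation and answer each query $y$
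by finding $u(y)$ recursively. This takes at most
$2^{d_0}\,T(d_0)^{\lfloor d/d_0\rfloor}=O(1.6^d)$ queries, with polynomial
overhead per query.
\end{proof}

\section{Conclusion}

Randomness is not needed to bring the base of the policy iteration bound down
from a power of $k$ to $O(\log k)$, at the price of a factor
$k^{O(\sqrt d)}$. We do not know whether this factor can be replaced by a
fixed power of $k$. We have not optimized the constants, and the one hidden
in the bound for cubes is very large.

Both of our bounds remain exponential in $d$, so a deterministic counterpart
of the subexponential bound for \textsc{Random-Facet} is still missing. It
would also be valuable to extend Theorem~\ref{thm:grid} to general linear
programs. Our proof uses that an entering label always replaces a label of
its own coordinate, and general pivot steps have no such property.

\end{document}
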